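# Log-log collapse of vortex solitons of every winding number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every winding number $m\ge1$ we classify the finite-time blow-up of spin-$m$ solutions of the planar cubic NLS whose mass is slightly above that of the vortex soliton. Every such solution of negative energy blows up with the vortex profile at the log-log rate. This regime is open, and any other blow-up is at least as fast as $(T-t)^{-1}$. The proof uses no spectral hypothesis and no numerical computation.

## 1. Introduction

Consider
$$iu_t+\Delta u+|u|^2u=0\quad\text{on }\mathbb R^2,\qquad M(u)=\int|u|^2,\quad E(u)=\int|\nabla u|^2-\frac12\int|u|^4 .$$
The flow preserves the space $H^1_m$ of $H^1$ functions of the form $e^{im\theta}f(r)$. The vortex soliton $Q=e^{im\theta}R(r)$ is the solution in $H^1_m$ of $\Delta Q-Q+|Q|^2Q=0$ with $R>0$. We take $m\ge1$; negative $m$ follow by reflection.

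### Previous results

For the ground state ($m=0$), log-log blow-up was constructed by Perelman [P] in one dimension. The theory near the ground-state mass is due to Merle and Raphaël [MR, R]. It rests on a coercivity statement called the Spectral Property, which in dimensions $2\le d\le12$ has been checked with computer assistance, for $d=11,12$ only in the radial case [FMR, YRZ].

For vortices, the best result I know is that of Simpson and Zwiers [SZ]. Assuming a spin-$m$ Spectral Property, they obtain an open set of well-prepared data in $H^1_m$ that blow up at the log-log rate with profile $Q$. They verify the assumption numerically for $m=1$ and report that it fails for $m=2,3$. They also conjecture the dichotomy in Theorem 1(b) below.

Three recent results are related but do not produce vortex blow-up:

- Kwak and Kwon [KK] prove a time-averaged, one-sided log-log bound for all radial blow-up solutions.
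- Zhang [Z] proves that the mass of any $H^1$ blow-up solution splits into an $L^2$ part and finitely many atoms, each of at least the ground-state mass.
- Kim [K] excludes non-threshold embedded eigenvalues for ground states. That result does not treat vortices, internal modes or threshold resonances.

### New results

Put $\ell(t)=\log|\log(T-t)|$. A solution with forward lifespan $T$ is a **log-log solution** if $T<\infty$ and there are continuous $\lambda(t)>0$, $\gamma(t)\in\mathbb R$ and $u^*\in L^2$ such that, as $t\to T$,
$$\lambda(t)^2=\frac{2\pi(T-t)}{\ell(t)}\Big(1+O\Big(\frac{\log \ell(t)}{\ell(t)}\Big)\Big),\tag{1.1}$$
$$\big\|\nabla\big(\lambda e^{-i\gamma}u(t,\lambda\,\cdot)-Q\big)\big\|_{L^2}=O(1/\ell(t)),\tag{1.2}$$
$$u(t)-\lambda^{-1}e^{i\gamma}Q(\cdot/\lambda)\to u^*\quad\text{in }L^2.\tag{1.3}$$

**Theorem 1.** For every $m\ge1$ there are $\alpha,c>0$ such that the following hold for all nonzero $u_0\in H^1_m$ with $M(u_0)<M(Q)+\alpha$.

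- **(a)** If $E(u_0)<0$, then $u$ is a log-log solution.
- **(b)** If $T<\infty$, then either $u$ is a log-log solution, or $E(u_0)>0$ and $\|\nabla u(t)\|_{L^2}\ge c\,E(u_0)^{-1/2}(T-t)^{-1}$ for $t$ near $T$.
- **(c)** The set of such $u_0$ that give log-log solutions is open in $H^1_m$.
- **(d)** If $E(u_0)=0$, then either $u=e^{it}Q$ up to scaling and phase, or $u$ is a log-log solution in at least one time direction.

This removes the spectral assumption from [SZ], covers all winding numbers, replaces well-prepared data by all negative-energy data near the threshold, and proves the conjectured dichotomy. Part (a) applies, for example, to $(1+\delta)Q$ for all small $\delta>0$.

Since $M(Q)\ge8\pi m$ (see §2), log-log collapse can concentrate arbitrarily large mass at one point, as [SZ] suggested. The constant $\alpha$ is not effective, and stability is asserted only within $H^1_m$.

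### Method and credit

The proof has three new steps.

1. The linearized flow has no nonzero imaginary eigenvalue in $\dot H^1_m$ (§3). We use a double Darboux transformation, modelled on the one-dimensional identities of [CGNT, Ma], and a generalized Pohozaev function as in [SW]. Our last-zero argument for embedded eigenvalues is of the kind used in [K].
2. By duality, this fact alone makes the virial form coercive after a finite-rank correction (§4). The link between invariant covariances and eigenvectors is known in linear dynamics [BG].
3. A single test function gives a lower bound on the radiated mass (§8).

The nonlinear framework is that of Merle and Raphaël [MR, R]: almost self-similar profiles, a local virial inequality, and a Lyapunov functional built from the mass flux. All estimates needed from that framework are proved here.

## 2. Notation and quoted facts

We identify $e^{im\theta}f(r)$ with its profile $f$. Thus $\Delta=\partial_r^2+r^{-1}\partial_r-m^2r^{-2}$, and conjugation and the splitting $f=f_1+if_2$ refer to the profile. Integrals are over $\mathbb R^2$ unless indicated. Set
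$$(f,g)=\operatorname{Re}\int f\bar g,\qquad \|f\|^2=\int|f'|^2+\frac{m^2}{r^2}|f|^2,\qquad \|f\|_{\rm loc}=\|\langle r\rangle^{-2}f\|_2,\qquad\Lambda=1+r\partial_r .$$
Let $\mathcal S$ be the Schwartz functions of spin $m$, and let $\dot H$ be their completion in $\|\cdot\|$. From the definition and from $|f(r)|^2\le\int_0^\infty|ff'|\,d\rho$,
$$\|f/r\|_2\le\|f\|,\qquad \|f\|_\infty^2\le\frac{\|f\|^2}{4\pi m}.\tag{2.1}$$
In particular $\|\cdot\|_{\rm loc}^2$ is a compact quadratic form on $\dot H$. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

We use the following known facts.

**(F1)** The equation is locally well posed in $H^1$, mass and energy are conserved, and $\|u(t)\|\to\infty$ as $t\to T$ if $T<\infty$ [GV].

**(F2)** The profile $R$ exists and is unique [IW, Mi]. It is $r^m$ times a smooth positive function of $r^2$. At infinity, $R\sim cr^{-1/2}e^{-r}$ and $R'/R\to-1$. Moreover $E(R)=0$ and $\|R\|^2=M(R)$.

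**(F3)** On $H^1_m$ we have $E(f)\ge\|f\|^2(1-M(f)/M(R))$. Equality holds only for multiples of rescalings of $R$ [FG].

By (2.1), $2\|R\|^2=\int R^4\le\|R\|^2M(R)/(4\pi m)$, so $M(R)\ge8\pi m$.

We also use a standard consequence of (F3).

**(F4)** If $f\neq0$, $M(f)<M(R)+\alpha$ and $E(f)\le\alpha\|f\|^2$, then after a scaling and a phase rotation $f$ is within $o_{\alpha\to0}(1)$ of $R$ in $H^1$.

Indeed, normalize a sequence with $\alpha_n\to0$ by $\|f_n\|=\|R\|$. The embedding $H^1_m\subset L^4$ is compact, so (F3) forces any weak limit to be an optimizer and the norms to converge.

Let $L_+=-\Delta+1-3R^2$, $L_-=-\Delta+1-R^2$ and $c_0=\frac14\|rR\|_2^2$. Then
$$L_-R=0,\quad L_+\Lambda R=-2R,\quad L_-(r^2R)=-4\Lambda R,\quad(\Lambda R,R)=0,\quad(\Lambda R,r^2R)=-4c_0.\tag{2.2}$$

## 3. A linear Liouville theorem

**Theorem 2.** If $\mu\in\mathbb R\setminus\{0\}$ and $f,g\in\dot H$ satisfy $L_+f=\mu g$ and $L_-g=\mu f$, then $f=g=0$. In $\dot H$, the kernel of $L_+$ is trivial and the kernel of $L_-$ is spanned by $R$.

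In this section $\partial=r\partial_r$ is differentiation in $\log r$, also written with a dot. Define
$$p=\dot R/R,\qquad n=r^2R^2,\qquad D=2p^2+n-2r^2-2m^2,\qquad A=m^2+4+4p+2D .$$
The equation for $R$ gives
$$\dot p=m^2+r^2-n-p^2=-\tfrac12(D+n),\qquad \dot n=2(1+p)n,\tag{3.1}$$
$$\dot D=-2pD+2n-4r^2=2(1-p)D+4(m^2-p^2).\tag{3.2}$$
At the origin, $p=m+O(r^2)$ and $D=O(r^2)$.

**Lemma 3.** For all $r>0$ we have $A+D>0$, $A\ge2$ and $D\le2r$. Consequently the matrix
$$\begin{pmatrix}r^2+A+D&-r^2\\-r^2&r^2+A-D\end{pmatrix}$$
is positive definite.

*Proof.* **First inequality.** Put $Y=D+\frac43p+\frac49$. By (3.1) and (3.2),
$$\partial(r^{-2/3}R^2Y)=\tfrac43r^{-2/3}R^2\big(2m^2-\tfrac29-r^2\big).$$
The function $r^{-2/3}R^2Y$ vanishes at $0$ and $\infty$, and it first increases and then decreases. Hence $Y>0$, and $A+D=3Y+m^2+\frac83>0$.

**Second inequality.** Put $W=D+2p+1$, so that $A=m^2+2+2W$ and
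$$\dot W=(1-2p)W+4m^2-1-n .$$
We have $W(0)=2m+1$. L'Hôpital's rule applied to $(R^2W/r)/(R^2/r)$ gives $W(\infty)=0$.

If $A<2$ somewhere, then $W$ attains a minimum $-w$ with $w>m^2/2$. We work at that point. From $W=Y+\frac23p+\frac59$ we get $p<-\frac{19}{12}$, so $D=Y-\frac43p-\frac49>1$. Since $2p=-(w+1+D)$, the conditions $\dot W=0$ and $\ddot W\ge0$ read
$$4m^2-1=n+w(w+2+D),\qquad (D-1)n\ge Dw .$$
As $D+D/(D-1)\ge4$, it follows that
$$4m^2-1\ge w(w+6)>\tfrac14m^4+3m^2 .$$
This says $(m^2/2-1)^2<0$, a contradiction.

**Third inequality.** We have $D/r\to0$ at the origin. L'Hôpital's rule applied to $R^2D/(rR^2)$ gives $D/r\to2$ at infinity. If $D>2r$ somewhere, then $D/r$ attains a maximum larger than $2$. There $\dot D=D$ and
$$0\ge\ddot D-D=D(1+2p+D)+n(D+4p),$$
so $p<0$. The two forms of (3.2) now give
$$(2|p|+1)D=4(p^2-m^2)<4p^2-1,\qquad(2|p|-1)D=4r^2-2n<4r^2 .$$
Thus $D<2|p|-1$ and $D^2<4r^2$, a contradiction.

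Finally, the matrix has positive trace and determinant $2Ar^2+A^2-D^2$. The determinant is positive because $-A<D\le2r$ and $A\ge2$. ∎

Define
$$\mathcal Tg=r^{-2}\partial(g/R),\qquad\mathcal K\phi=-R(\partial+2p+2)\phi,\qquad\mathcal M_\pm=r^{-2}(-\partial^2+r^2+A\pm D).$$
By (3.1),
$$L_-=\mathcal K\mathcal T,\qquad \mathcal M_-=-R\,\partial\,\frac1{r^2R}(\partial+p+2).\tag{3.3}$$
The key identity is
$$\mathcal TL_+\mathcal K\phi=-\frac1{r^2R}(\partial+p+2)\mathcal M_+(R\,\partial\phi).\tag{3.4}$$
To check it, multiply by $r^4$. The two operators become
$$(\partial-2)(\partial^2+2p\partial+2n)(\partial+2p+2)\quad\text{and}\quad(\partial+2p)(\partial^2+2p\partial+6\dot p+2n-4p-4)\partial .$$
Using $\dot n=2(1+p)n$ and $\ddot p+2p\dot p+\dot n=2r^2$, both expand to
$$\partial^4+4p\partial^3+(8\dot p+4p^2-4p-4+2n)\partial^2+\big(12r^2-4(p+2)n-4\dot p-8p^2-8p\big)\partial .$$

*Proof of Theorem 2.* We may take $f,g$ real and $\mu>0$. Put
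$$z=R\,\partial\mathcal Tg,\qquad y=\mu^{-1}\mathcal M_+z.$$
By (3.3) and (3.4), $\mathcal M_-y=\mu z$. That is,
$$\ddot z=(r^2+A+D)z-\mu r^2y,\qquad\ddot y=(r^2+A-D)y-\mu r^2z.\tag{3.5}$$
By elliptic regularity, $g/R$ is a smooth function of $r^2$, so $z,y\to0$ at the origin.

The Riccati equation for $R'/R$ shows that all its $r$-derivatives tend to zero at infinity. So for $r\ge1$, the equations for $f,g$ express $z,y$ as combinations of $f,g,f',g'$ with bounded coefficients. Hence $\int_1^\infty(z^2+y^2)\,dr/r<\infty$.

*Case $0<\mu\le1$.* By (3.5) and Lemma 3, $z^2+y^2$ is convex in $\log r$. It tends to zero at $-\infty$ and is integrable at $+\infty$, so it vanishes. Thus $g=(a_1+a_2r^2)R$. Then $\mu^2g=L_+L_-g=8a_2R$, which forces $g=0$ and $f=0$.

*Case $\mu>1$.* Put $\kappa=\sqrt{1+\mu}$. At infinity, the system for $r^{1/2}(f\pm g)$ is an integrable perturbation of a constant-coefficient system with simple roots $\pm i\sqrt{\mu-1}$ and $\pm\kappa$. By Levinson's theorem it has a basis of solutions with the corresponding exponential asymptotics. Only the decaying one is compatible with $f,g\in\dot H$.

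So a nonzero solution has $-f\sim g\sim ar^{-1/2}e^{-\kappa r}$ with $a\ne0$, with the corresponding asymptotics for derivatives. It follows that
$$z\sim(\kappa-1)^2g,\qquad y\sim-(\kappa-1)^2g.$$
Let $(r_0,\infty)$, with $r_0\ge0$, be the maximal interval of this form on which $zy<0$. By (3.5) and Lemma 3, both $z^2$ and $y^2$ are convex in $\log r$ there. One of them tends to zero at both ends, and so vanishes identically. This is a contradiction.

*Kernels.* The solutions of $L_-g=0$ that are regular at the origin form a line, spanned by $R$.

Suppose $L_+f=0$ with $f\in\dot H$ real. Then $f,f'=O(R)$ at infinity, and $(f,R)=0$ by (2.2). The function
$$\phi=-(rR)^{-2}\int_0^rfR\,\rho\,d\rho$$
is therefore bounded, smooth in $r^2$, and satisfies $\mathcal K\phi=f$.

Put $z=R\dot\phi=-f-(2p+2)R\phi$. It tends to zero at both ends. By (3.4), $\mathcal M_+z=a/(r^2R)$ for a constant $a$, and regularity at the origin gives $a=0$. So $z^2$ is convex in $\log r$, and $z=0$. Hence $\phi$ is constant and $f$ is a multiple of $\Lambda R$. By (2.2), $f=0$. ∎

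## 4. A replacement for the Spectral Property

Regard $\dot H$ as a real Hilbert space, and set
$$\mathcal L\epsilon=L_-\epsilon_2-iL_+\epsilon_1,\qquad\Pi\epsilon=\epsilon-\frac{(\epsilon,iR)}{M(R)}\,iR,$$
$$d(\epsilon)=|(\epsilon,R)|+|(\epsilon,r^2R)|+|(\epsilon,i\Lambda R)|+|(\epsilon,iR)|,\qquad X=\{\epsilon\in\dot H:d(\epsilon)=0\}.$$
Let $\mathcal L^*$ be the adjoint of $\mathcal L$ for $(\cdot,\cdot)$. Let $\mathcal B$ be the space of finite sums $B(\epsilon)=\sum a_j(\epsilon,\phi_j)^2$ with $a_j\in\mathbb R$ and $\phi_j\in\mathcal S$. The derivative of $B$ along $\epsilon_s=\Pi\mathcal L\epsilon$ is
$$B^\sharp(\epsilon)=2\sum a_j(\epsilon,\phi_j)(\epsilon,\mathcal L^*\Pi\phi_j).$$

We use the following remark twice. If a bounded quadratic form $q$ is coercive on $X$, then $q(\epsilon)\ge c\|\epsilon\|^2-Cd(\epsilon)^2$ on $\dot H$. This follows from $\operatorname{dist}(\epsilon,X)\lesssim d(\epsilon)$ and Young's inequality.

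**Proposition 4.** For every $C_0>0$ there are $B\in\mathcal B$ and $C>0$ such that
$$B^\sharp(\epsilon)\ge C_0\|\epsilon\|^2_{\rm loc}-\tfrac14\|\epsilon\|^2-Cd(\epsilon)^2\qquad\text{for all }\epsilon\in\dot H.$$

*Proof.* **Step 1: $\Pi\mathcal L$ has no eigenvector with imaginary eigenvalue in the complexification $X_{\mathbb C}$.** Such a vector is a pair of complex functions with
$$L_-\epsilon_2=i\mu\epsilon_1,\qquad -L_+\epsilon_1+aR=i\mu\epsilon_2$$
for some $a\in\mathbb C$ and $\mu\in\mathbb R$.

If $\mu\ne0$, apply Theorem 2 to $f=\epsilon_1$ and $g=-i\epsilon_2+aR/\mu$. This gives $\epsilon_1=0$ and $\epsilon_2\in\mathbb CR$. If $\mu=0$, Theorem 2 and (2.2) give $\epsilon_1\in\mathbb C\Lambda R$ and $\epsilon_2\in\mathbb CR$. In both cases the constraints defining $X$ force $\epsilon=0$.

**Step 2: there is no invariant covariance.** Suppose that $e_j\in X$, $\sum\|e_j\|^2<\infty$, and $\sum_jB^\sharp(e_j)=0$ for every $B\in\mathcal B$. We claim that all $e_j$ vanish.

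Define the Hilbert–Schmidt operator $J:\dot H^*\to\ell^2$ by $J\phi=((e_j,\phi))_j$. The hypothesis says that
$$\langle J\phi,J\mathcal L^*\Pi\phi\rangle_{\ell^2}=0\qquad(\phi\in\mathcal S).$$
On $\dot H^*$, the operator $\mathcal L^*\Pi$ is a bounded perturbation of $-i(\Delta-1)$, by (2.1). It therefore generates a strongly continuous group $U(s)$. The space $\mathcal S$ is a core, because it is dense and invariant under the free group. Hence $\|JU(s)\phi\|_{\ell^2}=\|J\phi\|_{\ell^2}$ for all $\phi$ and $s$.

After complexification, $J\phi\mapsto JU(s)\phi$ thus extends to a strongly continuous unitary group on the closure of the range of $J$. By the spectral theorem, we may identify this space with some $L^2(\Omega)$, and the group with multiplication by $e^{is\mu(\omega)}$, where $\mu$ is real.

Since $J$ is Hilbert–Schmidt, there is $h\in L^2(\Omega;\dot H_{\mathbb C})$ with $(J\phi)(\omega)=\langle h(\omega),\phi\rangle$. Since $J$ annihilates the four constraint functions, $h(\omega)\in X_{\mathbb C}$ almost everywhere. For almost every $\omega$,
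$$\langle h(\omega),U(s)\phi\rangle=e^{is\mu(\omega)}\langle h(\omega),\phi\rangle$$
holds on a countable dense set of pairs $(s,\phi)$, and hence for all pairs. Differentiating at $s=0$ with $\phi\in\mathcal S$ gives $\Pi\mathcal Lh(\omega)=i\mu(\omega)h(\omega)$. By Step 1, $h=0$. So $J=0$, which proves the claim.

**Step 3: duality.** Let $\mathcal C$ be the set of nonnegative symmetric operators on $X$ of trace at most $1$. It is convex and weak-$*$ compact in the dual of the compact operators. For $G=\sum e_j\otimes e_j\in\mathcal C$, put
$$I(B,G)=\sum_j\big(B^\sharp(e_j)-C_0\|e_j\|_{\rm loc}^2\big).$$
This is the trace of $G$ against a compact operator. It is affine in each variable and continuous in $G$. The minimax theorem [F], which applies to such functions when one convex set is compact, gives
$$\sup_B\min_GI=\min_G\sup_BI.$$
By Step 2, $\sup_BI=+\infty$ unless $G=0$, so the right side is $0$.

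Choose $B$ with $\min_GI\ge-\frac18$. Taking $G$ of rank one shows that
$$B^\sharp-C_0\|\cdot\|^2_{\rm loc}+\tfrac14\|\cdot\|^2\ge\tfrac18\|\cdot\|^2\quad\text{on }X.$$
The remark before the proposition finishes the proof. ∎

**Lemma 5.** There are $r_0,c,C>0$ such that, for all $\epsilon\in\dot H$,
$$\|\epsilon\|^2+\int_{r\le r_0}|\epsilon|^2-\int R^2(3\epsilon_1^2+\epsilon_2^2)\ge c\|\epsilon\|^2-Cd(\epsilon)^2.$$

*Proof.* We have $L_-\ge0$ because $R>0$. Expanding (F3) to second order at $R$ gives $L_+\ge0$ on $R^\perp$.

It suffices to prove coercivity on $X$. If it fails for every $r_0$, take $\epsilon^{(j)}\in X$ with $\|\epsilon^{(j)}\|=1$ for which the left side, with $r_0=j$, is at most $1/j$. A weak limit $\epsilon$ lies in $X\cap H^1$. It satisfies
$$\int R^2(3\epsilon_1^2+\epsilon_2^2)\ge1,\qquad (L_+\epsilon_1,\epsilon_1)+(L_-\epsilon_2,\epsilon_2)\le0.$$
The second inequality forces $L_-\epsilon_2=0$ and $L_+\epsilon_1\in\mathbb RR$. By Step 1 above, $\epsilon=0$, contradicting the first. ∎

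## 5. Almost self-similar profiles

Write $\mathcal N(v)=\Delta v+|v|^2v$ and $F_b(v)=\mathcal N(v)-v+ib\Lambda v$. Note that
$$(\Delta+ib\Lambda)(e^{-ibr^2/4}f)=e^{-ibr^2/4}\big(\Delta+\tfrac{b^2r^2}4\big)f.\tag{5.1}$$
For small $b\neq0$, put
$$V_b=\tfrac{b^2r^2}4\,\chi\big(r-\tfrac2{|b|}+2\big),\qquad S_b(r)=\int_0^r\sqrt{1-V_b}\,d\rho,$$
and set $V_0=0$. Then $0\le V_b\le1$ and $\frac\pi4r\le S_b\le r$. Also
$$S_b(r)\ge\frac\pi{2|b|}+r-\frac2{|b|}\qquad\text{for }r\ge\frac2{|b|}-1.\tag{5.2}$$

**Lemma 6.** For small $b$ there is a real solution $P_b=P_{-b}$ of $(-\Delta+1-V_b)P_b=P_b^3$ with $|P_b|+|\nabla P_b|\lesssim e^{-S_b}$. The profile $Q_b=e^{-ibr^2/4}P_b$ is $C^1$ in $b$ with values in $\mathcal S$, and
$$Q_b=R+O(b),\qquad\partial_bQ_b=-\tfrac i4r^2R+O(b)\quad\text{in }\mathcal S,\qquad M(Q_b)=M(R)+c_0b^2+O(b^4).$$
There is an integer $K\ge0$ such that $\Psi_b=F_b(Q_b)$ satisfies
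$$\|\langle r\rangle^3\Psi_b\|_2^2+\|\langle r\rangle^3\nabla\Psi_b\|_2^2+\int\langle r\rangle^2|\Psi_b|(|Q_b|+|\nabla Q_b|)+|E(Q_b)|\le\Theta(b),\tag{5.3}$$
where $\Theta(b)=|b|^{-K}e^{-\pi/|b|}$ and $\Theta(0)=0$.

*Proof.* Let $H_b=-\Delta+1-V_b$. For bounded Lipschitz radial $\psi$ and real $f\in H^1_m$, Agmon's identity reads
$$(H_bf,e^{2\psi}f)=\|e^\psi f\|^2+\int(1-V_b-\psi'^2)e^{2\psi}f^2.$$
Take $\psi=\min(\vartheta S_b,j)$, use (2.1), and let $j\to\infty$. This gives
$$\|e^{\vartheta S_b}f\|\le\|re^{\vartheta S_b}H_bf\|_2\qquad(0\le\vartheta\le1).\tag{5.4}$$

Next, $\|f\|\lesssim\|r(L_+-V_b)f\|_2$ uniformly for small $b$. Otherwise there are $b_j\to0$ and $f_j$ with $\|f_j\|=1$ for which the right side tends to zero. By Theorem 2, $f_j\rightharpoonup0$ in $\dot H$. So $\|rR^2f_j\|_2\to0$, contradicting (5.4) with $\vartheta=0$.

Combining this bound with (5.4) gives
$$\|f\|_*:=\|e^{S_b/2}f\|\lesssim\|re^{S_b/2}(L_+-V_b)f\|_2.\tag{5.5}$$
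By the Fredholm alternative, $L_+-V_b:H^1_m\to H^{-1}_m$ is invertible.

The equation for $h=P_b-R$ is
$$(L_+-V_b)h=V_bR+3Rh^2+h^3.$$
By (5.5) and (2.1), the contraction principle solves it with $\|h\|_*\lesssim b^2$. Then (5.4) with $\vartheta=1$ gives $|P_b|\lesssim e^{-S_b}$.

For $b\ne0$ the norms $\|\cdot\|_*$ are locally equivalent in $b$, so the implicit function theorem gives $C^1$ dependence. We have
$$(H_b-3P_b^2)\partial_bP_b=(\partial_bV_b)P_b,\qquad |\partial_bV_b|\lesssim|b|\langle r\rangle^3.$$
So (5.5) gives $\|\partial_bP_b\|_*\lesssim|b|$. Interior elliptic estimates give the gradient bound, and also $h=O(b^2)$ and $\partial_bP_b=O(b)$ in $\mathcal S$. The last two bounds give $C^1$ dependence at $b=0$.

For the mass,
$$2(h,R)=-(L_+h,\Lambda R)=-\tfrac{b^2}4(r^2R,\Lambda R)+O(b^4)=c_0b^2+O(b^4).$$

By (5.1), $\Psi_b=e^{-ibr^2/4}(\frac{b^2r^2}4-V_b)P_b$, which is supported in $r\ge2/|b|-1$. By scaling, $E(Q_b)=-(\mathcal N(Q_b),\Lambda Q_b)=-(\Psi_b,\Lambda Q_b)$. So (5.3) follows from (5.2). ∎

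The derivative $F_b'$ of $F_b$ at $Q_b$ is symmetric for $(\cdot,\cdot)$. Scaling and direct computation give
$$F_b'\Lambda Q_b=2\mathcal N(Q_b)+\Lambda\Psi_b,\qquad F_b'(ir^2Q_b)=4i\Lambda Q_b-2br^2Q_b+ir^2\Psi_b.\tag{5.6}$$

## 6. Modulation and the corrected virial inequality

Let $u$ be as in Theorem 1, with energy $E$, and let $E_+=\max(E,0)$. Call a time $t$ *admissible* if $E\le\alpha\|u(t)\|^2$.

On an interval of admissible times, (F4) and the implicit function theorem give a decomposition
$$u(t,x)=\frac{e^{i\gamma}}\lambda v\Big(s,\frac x\lambda\Big),\qquad v=Q_b+\epsilon,\qquad\frac{ds}{dt}=\lambda^{-2},$$
$$(\epsilon,r^2Q_b)=(\epsilon,i\Lambda Q_b)=(\epsilon,iR)=0,\qquad|b|+\|\epsilon\|_{H^1}\le\sigma,\tag{6.1}$$
where $\sigma\to0$ as $\alpha\to0$. The relevant Jacobian pairs $\Lambda R,ir^2R,iR$ with $r^2R,i\Lambda R,iR$. By (2.2) it is triangular and invertible. The parameters are $C^1$ in time and depend continuously on $u(t)\in H^1_m$. Also $\lambda\|u\|=\|R\|+O(\sigma)$.

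From now on constants depend only on $m$, except in asymptotic estimates as $s\to\infty$ or $t\to T$. We take $\sigma$ small relative to these constants. Put
$$\mathcal E=\|\epsilon\|^2+\lambda^2|E|.$$
Since $\lambda^2E=E(v)$, we have $\mathcal E\lesssim\sigma$.

**Proposition 7.** There is $B\in\mathcal B$, depending only on $m$, such that $\beta=b+B(\epsilon)/c_0$ satisfies $|\beta-b|\lesssim\mathcal E$ and
$$c_0\beta_s\ge\tfrac12\mathcal E-2\lambda^2E_+-C\Theta(\beta),\tag{6.2}$$
$$\Big|\frac{\lambda_s}\lambda+\beta\Big|+|\beta_s|+|\gamma_s-1|^2\lesssim\mathcal E+\Theta(\beta).\tag{6.3}$$

*Proof.* In this proof $\Theta=\Theta(b)$. Put $\mathfrak a=\lambda_s/\lambda+b$ and $\mathfrak g=\gamma_s-1$. Then
$$v_s=iF_b(v)+\mathfrak a\Lambda v-i\mathfrak gv.\tag{6.4}$$
Since $\|\epsilon\|_\infty\lesssim\sigma$, for $\phi$ in a bounded subset of $\mathcal S$ we obtain
$$(\epsilon_s,\phi)=(i\Psi_b+iF_b'\epsilon-b_s\partial_bQ_b+\mathfrak a\Lambda Q_b-i\mathfrak gQ_b,\phi)+O\big(\|\epsilon\|_{\rm loc}^2+(|\mathfrak a|+|\mathfrak g|)\|\epsilon\|_{\rm loc}\big).\tag{6.5}$$
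Differentiating (6.1) and inverting the Jacobian gives
$$|b_s|+|\mathfrak a|+|\mathfrak g|\lesssim\|\epsilon\|_{\rm loc}+\Theta^{1/2}.\tag{6.6}$$
Expand the energy, using $\int|\epsilon|^4\lesssim\sigma^2\|\epsilon\|^2$ and (5.3):
$$2(\epsilon,\mathcal N(Q_b))=\|\epsilon\|^2-\lambda^2E-\int R^2(3\epsilon_1^2+\epsilon_2^2)+O(\sigma\|\epsilon\|^2+\Theta).\tag{6.7}$$

Take $\phi=i\Lambda Q_b$ in (6.5). The left side is $O(\sigma|b_s|)$ by (6.1). The terms $\mathfrak a\Lambda Q_b$ and $i\mathfrak gQ_b$ pair to zero with $\phi$, and $(\partial_bQ_b,i\Lambda Q_b)=c_0+O(b)$. By (5.3), (5.6) and (6.6),
$$(c_0+O(\sigma))b_s=2(\epsilon,\mathcal N(Q_b))+O(\|\epsilon\|^2_{\rm loc}+\Theta).$$
With (6.7), this gives $|b_s|\lesssim\mathcal E+\Theta$ and, for some constant $C_0$,
$$c_0b_s\ge\mathcal E-2\lambda^2E_+-C_0\big(\|\epsilon\|_{\rm loc}^2+\sigma\mathcal E+\Theta\big).\tag{6.8}$$

Next take $\phi=r^2Q_b$. By (5.6) and (6.1), $(iF_b'\epsilon,\phi)=-(\epsilon,ir^2\Psi_b)$. Also $(iQ_b,\phi)=0$ and $(\Lambda Q_b,\phi)=-4c_0+O(b)$. Hence $|\mathfrak a|\lesssim\mathcal E+\Theta$.

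Since $\mathcal N(Q_b)=R+O(b)$ in $\mathcal S$, (6.1) and (6.7) give
$$d(\epsilon)^2\lesssim\sigma\mathcal E+\Theta.\tag{6.9}$$

Now choose $B$ by Proposition 4, with the constant $C_0$ of (6.8). For fixed $\phi\in\mathcal S$ we have $(\epsilon,\phi)=(\epsilon,\Pi\phi)$ and $(iQ_b,\Pi\phi)=O(b)$. Also $iF_0'=\mathcal L$. So (6.5) gives
$$\frac d{ds}(\epsilon,\phi)=(\epsilon,\mathcal L^*\Pi\phi)+O_\phi\big((\sigma\mathcal E)^{1/2}+\Theta^{1/2}\big).$$
Therefore
$$\frac d{ds}B(\epsilon)=B^\sharp(\epsilon)+O\big(\sigma^{1/2}\mathcal E+(\mathcal E\Theta)^{1/2}\big).$$
In particular $|\beta_s|\lesssim\mathcal E+\Theta$. Adding this identity to (6.8), and using Proposition 4 and (6.9), yields
$$c_0\beta_s\ge\tfrac23\mathcal E-2\lambda^2E_+-C\Theta.$$

Finally, $|\beta-b|\lesssim\|\epsilon\|^2$, and $\Theta'$ vanishes to infinite order at $0$. So
$$|\Theta(b)-\Theta(\beta)|\le\sigma\mathcal E.\tag{6.10}$$
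This gives (6.2) and (6.3). ∎

From now on $\Theta=\Theta(\beta)$. Note that $|\beta|\le2\sigma$. For a large constant $C_1$, set $\lambda_\pm=\lambda e^{\pm C_1\beta}=(1+O(\sigma))\lambda$. By (6.2) and (6.3),
$$(\log\lambda_-)_s\le-\beta+C(\lambda^2E_++\Theta),\qquad(\log\lambda_+)_s\ge-\beta-C(\lambda^2E_++\Theta).\tag{6.11}$$

If all times in $[t_0,T)$ are admissible, then $s\to\infty$ as $t\to T$. Otherwise $|\lambda_s/\lambda|\le1$ would keep $\lambda$ bounded above and below. We would then have $T<\infty$ with $\|u\|$ bounded, contradicting (F1).

## 7. The trapped regime

By (6.2) and (6.11), we can fix a small $\kappa_0>0$ such that
$$\beta>0,\quad \lambda^2E_+\le2\kappa_0\beta^2\qquad\Longrightarrow\qquad\beta_s\ge-\tfrac14\beta^2,\quad(\log\lambda_-)_s\le-\tfrac12\beta.\tag{7.1}$$
Call a time *trapped* if
$$\beta>0,\qquad\lambda^2E_+<\kappa_0\beta^2,\qquad E<\tfrac\alpha2\|u(t)\|^2.$$
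This is an open condition on $u(t)\in H^1_m$.

**Lemma 8.** If $t_0$ is trapped, then all later times are admissible, $\beta$ stays positive, and $T<\infty$. For large $s$,
$$\frac\pi\beta\le\log s+C\log\log s,\qquad\lambda^2|E|\le\Theta.\tag{7.2}$$

*Proof.* As long as the times are admissible and the hypothesis of (7.1) holds, $\lambda_-$ decreases and $(\log(\lambda_-/\beta))_s\le-\beta/4$. Moreover $\beta$ cannot reach zero at finite $s$.

So $\lambda/\beta$ and $1/\|u\|$ exceed their values at $t_0$ by at most a factor $1+O(\sigma)$. By continuity, admissibility and the hypothesis of (7.1) persist up to $T$.

By (7.1), $\beta\gtrsim1/s$ for large $s$, and hence $\lambda/\beta\to0$. Consequently, for large $s$,
$$(\beta-\lambda_-)_s\ge\tfrac12\beta\lambda_--C\lambda^2E_+-C\Theta\ge-(\beta-\lambda_-)^3.$$
Thus $\beta\gtrsim s^{-1/2}$ and $\lambda\lesssim e^{-c\sqrt s}$. In particular $T=t_0+\int\lambda^2\,ds<\infty$.

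Put $\hat\beta=\beta-1/s$. Then $1/\hat\beta-1/\beta=O(1)$, and (6.2) gives $\hat\beta_s\ge-C\Theta(\hat\beta)$ for large $s$. Hence $(\hat\beta^{K+2}e^{\pi/\hat\beta})_s\le C$, and so $\beta^{K+2}e^{\pi/\beta}\lesssim s$.

This proves the first part of (7.2). It also gives $\Theta\ge s^{-2}$ for large $s$, which proves the second. ∎

## 8. Mass ejection

Assume that there is a trapped time, and take $s$ large enough for (7.2). Then
$$c_0\beta_s\ge\tfrac12\mathcal E-C\Theta.\tag{8.1}$$
Set
$$k=K+5,\qquad r_*=\beta^{-k},\qquad\Gamma=e^{-\pi/\beta},\qquad\mathcal F=\int_{r_*\le r\le2r_*}|v|^2 .$$
We write $O^*(Y)$ for a quantity bounded by $\beta^{-C}Y$.

**Lemma 9.** There are a constant $c_1>0$ and a $C^1$ function $Z(s)=O^*(\Gamma^{-1/2})$ such that
$$Z_s\ge c_1-Cr_*\Gamma^{-1}\mathcal F-O^*\big(\Gamma^{-1/2}(\mathcal E+\Gamma)\big).$$

*Proof.* **The test function.** Let $\varphi$ solve
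$$\big(\Delta-1+\tfrac{\beta^2r^2}4+P_\beta^2\big)\varphi=0\quad(r\ge1),\qquad\varphi(1)=0,\quad\varphi'(1)=1.$$
Put $q=1-\beta^2r^2/4$ and $S^0(r)=\int_0^r\sqrt{q_+}\,d\rho$. Then $S^0\le\min(S_\beta,\frac\pi{2\beta})$. We claim that
$$|\varphi|+\frac{|\varphi'|}{\langle\beta r\rangle}+\frac{|\partial_\beta\varphi|}{r^3}\lesssim\beta^{-1}r^{-1/2}e^{S^0}.\tag{8.2}$$

The function $\psi=r^{1/2}\varphi$ solves $\psi''=(q+O(r^{-2}))\psi$. Let $\omega=\max(|q|^{1/2},\beta)$ and $I=\psi^2+\psi'^2/\omega^2$. Then $I'\le aI$, where
$$a=\frac{|\omega^2+q|}\omega+\frac C{r^2\omega}+\frac{2\max(-\omega',0)}\omega .$$
The first term equals $2\sqrt{q_+}$, except on an interval of length $O(\beta)$ where it is at most $2\beta$. The second has integral $O(1)$, as one sees by splitting at $r=1/\beta$. The third has integral at most $2\log(1/\beta)$. Thus
$$\exp\int_1^ra\,d\rho\lesssim\beta^{-2}e^{2S^0},$$
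which bounds $\varphi$ and $\varphi'$.

The derivative $\partial_\beta\psi$ solves the same equation, with zero data and a source $O(\beta r^2|\psi|)$. Since $\omega\ge\beta$, Duhamel's formula with the same integrating factor completes the proof of (8.2).

Now define
$$\zeta=(1-\chi(r))\chi(r/r_*),\qquad\Phi=e^{-i\beta r^2/4}\zeta\varphi,\qquad Z=(v,i\Phi).$$
The function $\Phi$ is supported in $r\le2r_*$. By (8.2) and Lemma 6,
$$|\Phi|+|\Lambda\Phi|+|\partial_\beta\Phi|=O^*(\Gamma^{-1/2}),\qquad|P_\beta\Phi|=O^*(1).\tag{8.3}$$
This gives the bound on $Z$. Also $\eta=v-Q_\beta$ satisfies $\|\eta\|_\infty\lesssim\|\eta\|\lesssim\mathcal E^{1/2}$.

**The derivative.** Equation (6.4) remains true with $b$ replaced by $\beta$, so
$$Z_s=(F_\beta(v),\Phi)+\Big(\frac{\lambda_s}\lambda+\beta\Big)(\Lambda v,i\Phi)-\mathfrak g(v,\Phi)+\beta_s(v,i\partial_\beta\Phi).$$
Call a term *negligible* if it is $O^*(\Gamma^{-1/2}(\mathcal E+\Gamma))$. In particular, any term $O^*(\mathcal E^{1/2})$ is negligible.

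By (8.3), $(v,\Phi)=O^*(1+\Gamma^{-1/2}\mathcal E^{1/2})$. So by (6.3) and (8.3), the last three terms are negligible. The term $((|v|^2-P_\beta^2)v,\Phi)$ is negligible too, because
$$\big|(|v|^2-P_\beta^2)v\big|\lesssim P_\beta^2|\eta|+|\eta|^2.$$
By (5.1) and the equation for $\varphi$, what remains of $Z_s$ is
$$\big(v,\,e^{-i\beta r^2/4}[\Delta,\zeta]\varphi\big).$$
The commutator is supported in two annuli.

On $1\le r\le2$, we replace $v$ by $Q_\beta$, with a negligible error. There $P_\beta$ and $\varphi$ solve the same linear equation. By Green's formula and constancy of the Wronskian, the contribution is
$$2\pi\,r(P_\beta\varphi'-P_\beta'\varphi)\big|_{r=2}=2\pi P_\beta(1)\ge\pi R(1)=:2c_1 .$$

On $r_*\le r\le2r_*$, (8.2) gives $|[\Delta,\zeta]\varphi|\lesssim(r_*\Gamma)^{-1/2}$. The contribution is therefore at most $C(r_*\mathcal F/\Gamma)^{1/2}\le c_1+Cr_*\mathcal F/\Gamma$ in absolute value. ∎

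Fix a smooth $\xi$ with $\xi=1$ on $[0,\frac12]$, $\xi'<0$ on $(\frac12,3)$ and $\xi=0$ on $[3,\infty)$. Define
$$\varrho=\lambda_-\beta^{-k},\qquad N=\int\xi(|x|/\varrho)\,|u|^2\,dx,\qquad\mathcal J=N-M(R)-\beta^{k+2}\Gamma Z-\beta^{2k-1}.$$

**Lemma 10.** There is a constant $C_2$ such that
$$\mathcal J_s\le-\beta^{k+3}\Gamma,\tag{8.4}$$
$$c\,\mathcal E-C\beta^3\le\mathcal J-c_0\beta^2\le C_2(\beta^{-2k}\mathcal E+\beta^3).\tag{8.5}$$

*Proof.* Put $\tilde r=\varrho/\lambda=(1+O(\sigma))r_*$. By (6.11), (7.2) and (8.1),
$$-\frac{\varrho_s}\varrho=-(\log\lambda_-)_s+k\frac{\beta_s}\beta\ge\frac\beta2.$$
Local conservation of mass gives
$$N_s=\frac{\varrho_s}\varrho\int\frac r{\tilde r}\,|\xi'(r/\tilde r)|\,|v|^2+\frac2{\tilde r}\operatorname{Im}\int\xi'(r/\tilde r)\,\bar v\,\partial_rv .$$
Writing $v=Q_\beta+\eta$ shows that $\int_{r\ge\tilde r/2}|\partial_rv|^2\lesssim\mathcal E+\Gamma$. So Young's inequality yields
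$$N_s\le-c\beta\mathcal F+C\beta^{2k-1}(\mathcal E+\Gamma).$$
Lemma 9 and (6.3) give
$$(\beta^{k+2}\Gamma Z)_s\ge c_1\beta^{k+2}\Gamma-C\beta^2\mathcal F-O^*\big(\Gamma^{1/2}(\mathcal E+\Gamma)\big).$$
By (8.1) and $2k-2-K=k+3$,
$$(\beta^{2k-1})_s\ge c\beta^{2k-2}\mathcal E-C\beta^{k+3}\Gamma .$$
Combine these three estimates. As $\beta$ is small, the total coefficients of $\mathcal F$ and $\mathcal E$ in the bound for $\mathcal J_s$ are negative. The term $-c_1\beta^{k+2}\Gamma$ dominates the rest, and (8.4) follows.

For (8.5), the exponential decay of $Q_b$ gives
$$\mathcal J=M(Q_b)-M(R)+2(\epsilon,Q_b)+\int\xi(r/\tilde r)|\epsilon|^2+O(\beta^3).$$
By (6.1), $(\epsilon,Q_b)=(\epsilon,\mathcal N(Q_b))-(\epsilon,\Psi_b)$. Using Lemma 6, (6.7), (6.10) and (7.2), we obtain
$$\mathcal J-c_0\beta^2=\|\epsilon\|^2+\int\xi(r/\tilde r)|\epsilon|^2-\int R^2(3\epsilon_1^2+\epsilon_2^2)+O(\beta^3+\sigma^{1/2}\mathcal E).$$
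The upper bound follows from (2.1). The lower bound follows from Lemma 5, (6.9), (6.10) and $\mathcal E\le\|\epsilon\|^2+\Theta$. ∎

**Corollary 11.** For large $s$, we have $\mathcal E\lesssim\beta^3$, $N=M(R)+O(\beta^2)$, and
$$\frac\pi\beta=\log s+O(\log\log s).\tag{8.6}$$

*Proof.* Let $\mathcal D=\mathcal J-c_0\beta^2-2C_2\beta^3$. Whenever $\mathcal D\ge0$, (8.5) gives $\mathcal E\ge\beta^{2k+3}$. Then $\beta_s\ge c\beta^{2k+3}$ by (8.1), and so $\mathcal D_s<0$.

Since $\beta$ is positive and bounded, $\mathcal D$ must become negative, and it then stays negative. From that time on, (8.5) gives $\mathcal E\lesssim\beta^3$ and $\mathcal J=c_0\beta^2+O(\beta^3)$. This also gives the estimate for $N$.

Put $j=(\mathcal J/c_0)^{1/2}$. Then $1/j-1/\beta=O(1)$, and (8.4) gives $j_s\le-cj^{k+2}e^{-\pi/j}$. Hence $(j^{-k}e^{\pi/j})_s\ge c$, and so $\beta^{-k}e^{\pi/\beta}\gtrsim s$. Together with (7.2), this proves (8.6). ∎

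## 9. Proof of Theorem 1

**Proposition 12.** A solution with a trapped time is a log-log solution.

*Proof.* **Rate.** Let $\delta(s)=\log\log s/\log s$. By (6.3) and Corollary 11, $\lambda_s/\lambda=-\beta+O(\beta^3)$. Therefore
$$\frac d{dt}(\lambda^2\log s)=2\frac{\lambda_s}\lambda\log s+\frac1s=-2\pi+O(\delta(s)).$$
Since $\lambda^2\log s\to0$ and $\delta$ is eventually decreasing, integration gives
$$\lambda^2\log s=2\pi(T-t)\big(1+O(\delta(s))\big).$$
Also $|\log\lambda|\sim\pi s/\log s$, so $\ell(t)=\log s+O(\log\log s)$. This proves (1.1). Since $\|v-R\|\lesssim|b|+\|\epsilon\|\lesssim\beta$, we also get (1.2).

**Convergence away from the origin.** Fix $a>0$ and put $w=(1-\chi(r/a))u$. The radial inequality $r|u|^2\lesssim\|u\|_2\|u\|$ gives
$$\|(i\partial_t+\Delta)w\|_2\lesssim_a1+\|u\|.$$
The right side is integrable up to $T$, by (1.1). By Duhamel's formula, $w(t)$ converges in $L^2$.

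So there is $u^*$ with $u(t)\to u^*$ in $L^2(r\ge a)$ for every $a>0$, and $u^*\in L^2$ by conservation of mass. The same convergence holds for $\tilde u=u-\lambda^{-1}e^{i\gamma}Q(\cdot/\lambda)$.

**No further concentration.** Fix $t_1$ near $T$, and let $\xi_1=\xi(|x|/\varrho(t_1))$. By (1.1) and (8.6), $\int_{t_1}^T\|u\|\,dt\lesssim\lambda(t_1)/\beta(t_1)$. So for $t>t_1$, local conservation of mass gives
$$\int\xi_1|u(t)|^2\le N(t_1)+\frac C{\varrho(t_1)}\int_{t_1}^T\|u\|\,dt\le M(R)+C\beta(t_1)^2 .$$
On the other hand, $v-R\to0$ in $\dot H$. Hence, as $t\to T$,
$$\int\xi_1|u(t)|^2=M(R)+\int\xi_1|\tilde u(t)|^2+o(1).$$
Thus $\limsup_{t\to T}\int\xi_1|\tilde u(t)|^2\lesssim\beta(t_1)^2$, which tends to zero as $t_1\to T$. Together with the convergence away from the origin, this proves (1.3). ∎

**Proof of (a).** All times are admissible, and any time with $\beta>0$ is trapped. Suppose that $\beta\le0$ at all times. By (6.11),
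$$(\log\lambda_+)_s\ge|\beta|/2.$$
So $\lambda$ is bounded below. It is bounded above because $\lambda^2|E|\lesssim1$. Hence $\int|\beta|\,ds<\infty$, and so $\int\Theta\,ds<\infty$.

Integrating (6.2) now gives $\int\lambda^2|E|\,ds<\infty$. This contradicts the lower bound on $\lambda$. So there is a trapped time, and Proposition 12 applies.

**Proof of (b).** For $t$ near $T$ we have $E<\frac\alpha2\|u(t)\|^2$. If one such time is trapped, Proposition 12 applies.

Otherwise $\beta\le\kappa_0^{-1/2}\lambda\sqrt{E_+}$ near $T$. Since $\beta+C\Theta\le2\max(\beta,0)$ and $\lambda^2E_+\lesssim1$, (6.11) gives $(\log\lambda_+)_s\ge-C\lambda\sqrt{E_+}$. Thus
$$\frac{d\lambda_+}{dt}\ge-C\sqrt{E_+}.$$
As $\lambda\to0$, integration gives $\lambda\lesssim\sqrt{E_+}\,(T-t)$. This forces $E>0$ and is the second alternative.

**Proof of (c).** The second alternative in (b) is incompatible with (1.1) and (1.2). So, by the proof of (b), every log-log solution has a trapped time. By continuous dependence, that time is trapped for all nearby data. Proposition 12 applies to them.

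**Proof of (d).** All times are admissible, and $s$ ranges over $\mathbb R$. The time-reversed solution, with profile $\bar u(-t)$, has parameters $(\lambda,-\gamma,-b,\bar\epsilon)$.

Suppose that neither solution has a trapped time. Then $\beta\le0$ and $\pm b\le C\|\epsilon\|^2$, so $|\beta|\lesssim\mathcal E$. Now (6.2) gives
$$\beta_s\ge c\,\mathcal E\ge c'|\beta|\qquad\text{on }\mathbb R.$$
A negative value of $\beta$ would grow exponentially in size as $s\to-\infty$, which is impossible. Hence $\beta\equiv0$, $\mathcal E\equiv0$ and $b\equiv0$. By (6.3), $\lambda$ is constant and $\gamma_s=1$. So $u$ is the soliton, up to scaling and phase. ∎

## References

- [BG] F. Bayart, S. Grivaux, *Frequently hypercyclic operators*, Trans. Amer. Math. Soc. 358 (2006).
- [CGNT] S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, *Spectra of linearized operators for NLS solitary waves*, SIAM J. Math. Anal. 39 (2007).
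- [F] K. Fan, *Minimax theorems*, Proc. Natl. Acad. Sci. USA 39 (1953).
- [FG] G. Fibich, N. Gavish, *Theory of singular vortex solutions of the nonlinear Schrödinger equation*, Physica D 237 (2008).
- [FMR] G. Fibich, F. Merle, P. Raphaël, *Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schrödinger equation*, Physica D 220 (2006).
- [GV] J. Ginibre, G. Velo, *On a class of nonlinear Schrödinger equations I*, J. Funct. Anal. 32 (1979).
- [IW] J. Iaia, H. Warchall, *Nonradial solutions of a semilinear elliptic equation in two dimensions*, J. Differential Equations 119 (1995).
- [K] T. Kim, *Absence of non-threshold embedded eigenvalues for nonlinear Schrödinger equations*, arXiv:2610.26111.
- [KK] B. Kwak, S. Kwon, *A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schrödinger equation*, arXiv:2602.21968.
- [Ma] Y. Martel, *Asymptotic stability of solitary waves for the 1D cubic-quintic Schrödinger equation with no internal mode*, Probab. Math. Phys. 3 (2022).
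- [MR] F. Merle, P. Raphaël, Geom. Funct. Anal. 13 (2003); Invent. Math. 156 (2004); Ann. of Math. 161 (2005); Comm. Math. Phys. 253 (2005); J. Amer. Math. Soc. 19 (2006).
- [Mi] T. Mizumachi, *Vortex solitons for 2D focusing nonlinear Schrödinger equation*, Differential Integral Equations 18 (2005).
- [P] G. Perelman, *On the formation of singularities in solutions of the critical nonlinear Schrödinger equation*, Ann. Henri Poincaré 2 (2001).
- [R] P. Raphaël, *Stability of the log-log bound for blow up solutions to the critical non linear Schrödinger equation*, Math. Ann. 331 (2005).
- [SW] N. Shioji, K. Watanabe, *A generalized Pohožaev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$*, J. Differential Equations 255 (2013).
- [SZ] G. Simpson, I. Zwiers, *Vortex collapse for the $L^2$-critical nonlinear Schrödinger equation*, arXiv:1010.5864.
- [YRZ] K. Yang, S. Roudenko, Y. Zhao, *Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schrödinger equation in high dimensions*, Nonlinearity 31 (2018).
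- [Z] L. Zhang, *Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schrödinger equation*, arXiv:2612.14629.
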